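\documentclass[11pt]{article}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\zo}{\{0,1\}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\eps}{\varepsilon}
\title{Almost Optimal Deterministic Sparse Fourier Transforms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
A signal of length $N$ whose discrete Fourier transform $x$ is close to $k$-sparse can be recovered from $k\,\poly(\log N)$ random samples. Known deterministic methods take at least $k^2$ samples. We show that the exponent of $k$ can be lowered to $1+o(1)$ without randomness. For all $k\le N$ we construct an explicit set of
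\[ m=k\cdot 2^{O(\log^{4/5}k)}\cdot\log^{O(1)}N \]
sample positions from which $\ell_1$ minimization recovers every $x$ with $\ell_2$ error at most $\sigma_k(x)/\sqrt k$. Here $\sigma_k(x)$ is the $\ell_1$ distance from $x$ to the $k$-sparse vectors. We also give a deterministic algorithm that runs in time $k^{1+o(1)}\log^{O(1)}N$ and has $\ell_1$ error at most $2\sigma_k(x)+\|x\|_1/\poly(N)$. The main tool is a small explicit family of moduli for hashing integers, which we obtain by iterated dimension reduction.
\end{abstract}

\section{Introduction}
Recovering a sparse spectrum from a few samples is the problem with which compressed sensing began \cite{CRT}. For $x\in\C^N$, indexed by $\Z_N=\{0,\ldots,N-1\}$, the signal with spectrum $x$ is\footnote{We write $e(\theta)=\exp(2\pi i\theta)$ and $[d]=\{1,\ldots,d\}$. Logarithms and entropies are in base $2$. Families are multisets, and random choices from them are uniform.}
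\[ f_x(j)=\sum_{a\in\Z_N}x_a\,e(aj/N),\qquad j\in\Z_N. \]
Let $\sigma_k(x)$ be the $\ell_1$ distance from $x$ to the nearest $k$-sparse vector. Our benchmark is the following theorem on random samples \cite{CT,RV}.

\begin{theorem}[Cand\`es--Tao, Rudelson--Vershynin]
With probability at least $1/2$, a random set $\Omega\subseteq\Z_N$ of size $O(k\log^4N)$ has the following property. For every $x\in\C^N$, any $z$ that minimizes $\|z\|_1$ subject to $f_z=f_x$ on $\Omega$ satisfies $\|x-z\|_2=O(\sigma_k(x)/\sqrt k)$.
\end{theorem}

This bound is called the $\ell_2/\ell_1$ guarantee. The bound $\|x-z\|_1=O(\sigma_k(x))$ is the $\ell_1/\ell_1$ guarantee. There are also randomized \emph{sparse Fourier transforms}, which find a good sparse approximation to a given $x$ in time $k\,\poly(\log N)$ \cite{GMS,HIKP}.

No efficient way is known to certify that a random set of this size works. It has been an open problem to construct a comparable set explicitly, and to obtain a comparable running time deterministically. To our knowledge, all earlier deterministic methods with either guarantee use $\Omega(\min(k^2,N))$ samples for general $N$, even when the time for recovery is unrestricted.

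We achieve the optimal exponent of $k$, for every length $N$. Throughout, set
\[ W=2^{\log^{4/5}k}\cdot\log(2N). \]
For every $\alpha>0$ we have $kW^{O(1)}=O_\alpha(k^{1+\alpha}\log^CN)$, where $C$ does not depend on $\alpha$.

\begin{theorem}\label{th:main}
Fix $c\ge1$. For all $1\le k\le N$, a set $\Omega\subseteq\Z_N$ of size $kW^{O(1)}$ with the following property can be computed deterministically in time $kW^{O(1)}$. For every $x\in\C^N$, given the values of $f_x$ on $\Omega$, one can deterministically compute
\begin{enumerate}
\item[(i)] in time $kW^{O(1)}$, an $O(k)$-sparse $z$ with $\|x-z\|_1\le2\sigma_k(x)+N^{-c}\|x\|_1$;
\item[(ii)] in time $k^{3/2}W^{O(1)}$, an $O(k)$-sparse $z$ with $\|x-z\|_2\le\sigma_k(x)/\sqrt k+N^{-c}\|x\|_1$.
\end{enumerate}
\end{theorem}

As is customary for sparse Fourier transforms, we charge unit time for an arithmetic operation on complex numbers, a comparison, and an evaluation of $e(\cdot)$ or of an argument. All integers used have $\poly(\log N)$ bits. With $\ell_1$ minimization as the decoder, the additive term disappears.

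\begin{corollary}\label{cor:bp}
For all $1\le k\le N$, one can compute deterministically, in time $kW^{O(1)}$, a set $\Omega\subseteq\Z_N$ of size $kW^{O(1)}$ with the following property. For every $x\in\C^N$, any $z$ that minimizes $\|z\|_1$ subject to $f_z=f_x$ on $\Omega$ satisfies $\|x-z\|_2\le\sigma_k(x)/\sqrt k$. In particular, every $k$-sparse $x$ is recovered exactly.
\end{corollary}

We do not know whether the factor $k^{o(1)}$ can be made polylogarithmic, or whether the time in (ii) can be made almost linear.

\subsection{Related Work}
Prony's method recovers an exactly $k$-sparse spectrum from $2k$ consecutive samples, but it gives neither guarantee. Iwen \cite{Iwen10,Iwen13} gave stable deterministic algorithms that run in time $k^2\poly(\log N)$. They hash frequencies modulo primes, and they sample the signal between grid points. Merhi, Zhang, Iwen and Christlieb \cite{MZIC} used filters to obtain such a bound from samples on the grid. We use both ideas. Akavia \cite{Akavia} gave a different deterministic algorithm with running time $\poly(k,\log N)$. Li and Nakos \cite{LN} obtained the stronger $\ell_\infty/\ell_1$ guarantee from $k^2\poly(\log N)$ samples. For that guarantee a quadratic number is necessary.

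The closest result is that of Cheraghchi and Indyk \cite{CI}. They obtain the $\ell_1/\ell_1$ guarantee in deterministic time $k^{1+\alpha}(\log N)^{O_\alpha(1)}$ for the Walsh--Hadamard transform. Their method uses $\mathbb F_2$-linear lossless condensers, and so depends on the many subgroups of $\mathbb F_2^n$. The group $\Z_N$ may have no nontrivial proper subgroup at all.

When the measurements can be designed freely, expander graphs give the $\ell_1/\ell_1$ guarantee with subquadratically many measurements \cite{BGIKS}. In that setting there are also explicit restricted isometries with subquadratically many rows, due to Bourgain et al.\ \cite{BDFKK} and recently to K\"ummerle and Mixon \cite{KM}. These constructions do not supply sample sets in $\Z_N$. We do not claim that our samples give a restricted isometry.

The iterated reduction in our construction resembles Meka's explicit Johnson--Lindenstrauss family \cite{Meka}. That construction spreads out the mass of a vector, samples roughly the square root of the number of coordinates, and repeats. An expensive embedding is applied only at the end, when the dimension is small. To analyze a single step we adapt the prediction argument of Ta-Shma, Umans and Zuckerman \cite{TUZ}, who also iterate their condenser. They re-encode between steps, whereas we must preserve the distance of one fixed code. Our last step is Trevisan's extractor \cite{Trevisan,NW}, with the weak designs of Raz, Reingold and Vadhan \cite{RRV}, applied to the Chinese remainder code. The decoder follows the usual pattern of halving the number of unrecovered entries in each round, as in Porat and Strauss \cite{PS}.

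\subsection{Outline of Construction}
Sampling a trigonometric polynomial at $Q$ equally spaced points adds up its coefficients in each residue class modulo $Q$. So we look for a few moduli $Q\approx k$ such that, for every set $T$ of $k$ frequencies, most elements of $T$ are alone in their class for most $Q$. Bounding the collisions of each pair separately calls for at least $k$ moduli. This is the source of the quadratic bounds. We use only $W^{O(1)}$ moduli.

Start with the first $D=O(\log N)$ primes. Two distinct frequencies differ modulo at least half of them, so the difference is spread over the $D$ coordinates. With a seed of roughly $O(\log D)$ bits we sample a much shorter list. On this list most elements of $T$ remain distinct, although their differences are less well spread. Grouping the sampled moduli pairwise independently spreads the differences out again, and leaves a list of length about $\sqrt D$. We repeat this $O(\log\log D)$ times, and the seed lengths decrease geometrically. The result is a modulus $P$ for which $\log\log P$ is tiny.

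For frequencies below $P$ we can afford a construction whose seed length is polynomial in $\log\log P$. It brings the modulus down to $Q=kW^{O(1)}$. A smooth window lets us carry out the two reductions, modulo $P$ and then modulo $Q$, from samples in $\Z_N$.

Finally, the decoder reduces the number $t$ of unrecovered entries from $O(k)$ to zero. For the $\ell_2/\ell_1$ guarantee it hashes more accurately as $t$ falls, so that every round takes about the same number of samples.

\section{Preliminaries}
If $N<\max(300,10k)$ we read the whole signal and use the FFT. So assume $N\ge\max(300,10k)$, and put $n=\lceil\log N\rceil$. A nonzero integer of absolute value at most $2^n$ has at most $n$ prime divisors. For $R\ge3$, the $R$th prime is at most $2R\ln R$. A discrete Fourier transform of any length $M$ takes time $O(M\log M)$.

Let $T$ be a set and $h$ a function on it. An element $a\in T$ is \emph{isolated} by $h$ if $h(a')\ne h(a)$ for all other $a'\in T$. A family of functions is \emph{$(t,\eps)$-isolating} on a domain if, for every subset $T$ with $|T|\le t$, a random member fails to isolate at most $\eps|T|$ elements of $T$ in expectation. We identify a modulus $Q$ with the function $a\mapsto a\bmod Q$. Replacing a modulus by a multiple preserves isolation.

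We use two facts about entropy. First, the best guess for $Z$ given $Y$ is wrong with probability at most $H(Z\mid Y)$. This holds because a distribution with largest probability $p$ has entropy at least $\log(1/p)\ge1-p$. Second, if $Z,Z'$ are independent and identically distributed given $Y$, then Jensen's inequality gives
\begin{equation}\label{eq:collision}
H(Z\mid Y)\ge-\log\Pr[Z=Z'].
\end{equation}

The next three lemmas are standard, and we include their short proofs. The first constructs weak designs \cite{RRV}.

\begin{lemma}\label{lm:design}
For positive integers $\ell,d,w$, one can find in time $\poly(d,2^{w\ell})$ sets $S_1,\ldots,S_d\subseteq[w\ell]$ of size $\ell$ such that $\sum_{i'<i}2^{|S_i\cap S_{i'}|}\le(1+1/w)^\ell(i-1)$ for every $i$.
\end{lemma}
\begin{proof}
Split $[w\ell]$ into $\ell$ blocks of size $w$, and consider sets with one element in each block. If $S'$ is such a set and $S$ is a random one, then $\E\,2^{|S\cap S'|}=(1+1/w)^\ell$. Hence, given $S_1,\ldots,S_{i-1}$, a suitable $S_i$ exists. We find it by exhaustive search.
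\end{proof}

The second lemma evaluates a windowed signal between grid points. Fix $\eta=1/300$.

\begin{lemma}\label{lm:window}
For every integer $r\ge2$ there is a function $\varphi:[0,1]\to[0,1]$, equal to $1$ on $[\eta,1-\eta]$ and computable in time $\poly(r)$, with the following property. Let $y\in\C^M$ and $g(j)=\sum_{b=0}^{M-1}y_b\,e(bj/M)$. For every real $\tau$, the sum
\[ \sum_{b=0}^{M-1}\varphi(b/M)\,y_b\,e(b\tau) \]
is within $O(\pi^{-r})\|y\|_1$ of a linear combination of $O(r)$ values of $g$ at integers. The positions and coefficients do not depend on $y$ and are computable in $\poly(r)$ operations. The coefficients have modulus at most $1$.
\end{lemma}
\begin{proof}
Let $\varphi$ be the convolution of the indicator of $[\eta/2,1-\eta/2]$ with $r$ copies of the uniform density on $[-\eta/(2r),\eta/(2r)]$. It is an explicit continuous piecewise polynomial, supported on $[0,1]$ and equal to $1$ on $[\eta,1-\eta]$. Its transform $\hat\varphi(\xi)=\int\varphi(u)e(-u\xi)\,du$ is a phase times a product of sinc functions, and
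\[ |\hat\varphi(\xi)|\le\min\{1,\ \pi^{-r}(J/|\xi|)^r\},\qquad J=r/\eta. \]
The function $\varphi(u)e(uM\tau)$ on $[0,1]$ has the absolutely convergent Fourier series $\sum_j\hat\varphi(j-M\tau)e(uj)$. Putting $u=b/M$ shows that the sum in the lemma equals $\sum_{j\in\Z}\hat\varphi(j-M\tau)g(j)$. Keep the terms with $|j-M\tau|\le J$. Since $|g(j)|\le\|y\|_1$, the other terms contribute at most $2\pi^{-r}(1+J/(r-1))\|y\|_1$.
\end{proof}

The third lemma locates a frequency from phases.

\begin{lemma}\label{lm:locate}
Let $a\in\Z_N$ and $\alpha\in\C\setminus\{0\}$. Given approximations to $\alpha$ and to $\alpha\,e(2^ia/N)$ for $0\le i\le n$, each with error at most $|\alpha|/8$, one can find $a$ in $O(n)$ operations.
\end{lemma}
\begin{proof}
Each approximation has its argument correct to within $\arcsin(1/8)$. Taking ratios gives numbers $\theta_i$ within $1/8$ of $2^ia/N$ modulo $1$. Let $\gamma_0=\theta_0$, and let $\gamma_i$ be the point of $2^{-i}(\theta_i+\Z)$ nearest to $\gamma_{i-1}$. We claim that $\gamma_i$ is within $2^{-i}/8$ of $a/N$ modulo $1$. Indeed, some point of $2^{-i}(\theta_i+\Z)$ is that close. By induction it is within $3\cdot2^{-i}/8$ of $\gamma_{i-1}$, so it is the nearest one. Rounding $N\gamma_n$ gives $a$ modulo $N$.
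\end{proof}

\section{Main Construction}
A \emph{list of order $\ell$} is a sequence $(m_j)_{j\in\zo^\ell}$ of positive integers. It \emph{spreads} a set $T$ of integers if any two distinct elements of $T$ are incongruent modulo $m_j$ for at least half of the indices $j$. We begin with the step that roughly halves the order of a list.

\begin{lemma}\label{lm:step}
Let $d\ge4$ be a power of two. From a list $m$ of order $\ell$ and a seed in $[d]\times\zo^{6\ell}$, one can compute a list $m'$ of order
\[ \ell'=2\lceil\ell/4\rceil+4\log d, \]
each of whose entries is the least common multiple of at most $4d$ entries of $m$. If $m$ spreads $T$ and $1\le|T|\le t$, then $m'$ spreads a subset $T'\subseteq T$, depending on the seed, with
\[ \E\,|T\setminus T'|\le\frac{8\log t}{d}\,|T|. \]
\end{lemma}
\begin{proof}
Take $S_1,\ldots,S_d$ from Lemma~\ref{lm:design} with $w=6$. Since $(7/6)^4<2$, any two of these sets share at most $r=\lceil\ell/4\rceil+\log d$ elements. Let $(i,y)$ be the seed. For $j\in\zo^\ell$, let $y^j$ be $y$ with its bits in $S_i$ replaced by $j$.

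\emph{Sampling.} For $i'<i$, the index $y^j|_{S_{i'}}$ depends on at most $r$ bits of $j$. Form an intermediate sequence of moduli indexed by $(i',u)\in[d]\times\zo^r$. For $i'<i$ its entry is $m_{y^j|_{S_{i'}}}$, with the relevant bits of $j$ read from the first bits of $u$. For $i'\ge i$ its entry is $1$.

\emph{Spreading.} Identify $[d]\times\zo^r$ with the field $\mathbb F$ of $d2^r\ge4d$ elements, and fix $I\subseteq\mathbb F$ of size $4d$. For $(\beta,\gamma)\in\mathbb F^2$, let $m'_{\beta,\gamma}$ be the least common multiple of the intermediate entries at the positions $\beta\xi+\gamma$, $\xi\in I$. This list has $|\mathbb F|^2=2^{\ell'}$ entries and does not depend on $T$.

For the analysis, let $X$ be uniform on $T$ and independent of the seed, and put $Z_i=X\bmod m_{y|_{S_i}}$. By the chain rule,
\[ \sum_{i=1}^dH(Z_i\mid Z_1,\ldots,Z_{i-1},y)\le H(X)\le\log t. \]
So there are functions $G_{i,y}$ such that $G_{i,y}(Z_1,\ldots,Z_{i-1})\ne Z_i$ with probability at most $(\log t)/d$ over $X,i,y$. Given the seed $(i,y)$, let $T'$ consist of those $a\in T$ for which this prediction, made with $X=a$ and the string $y^j$, is wrong for at most $1/8$ of the indices $j$. Markov's inequality gives the stated bound on $\E|T\setminus T'|$.

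Let $a,a'\in T'$ be distinct. For at least $1/2-1/8-1/8=1/4$ of the indices $j$, their residues modulo $m_j$ differ and are both predicted correctly. For each such $j$ the two inputs to $G_{i,y^j}$ must differ. Hence $a\not\equiv a'$ modulo $m_{y^j|_{S_{i'}}}$ for some $i'<i$. It follows that at least a $1/(4d)$ fraction of the intermediate entries separate $a$ from $a'$.

For random $(\beta,\gamma)$, let $Y$ count the $\xi\in I$ for which the entry at $\beta\xi+\gamma$ separates $a$ from $a'$. These positions are uniform and pairwise independent. So $\E Y\ge1$ and $\E Y^2\le\E Y+(\E Y)^2$, which gives $\Pr[Y>0]\ge(\E Y)^2/\E Y^2\ge1/2$. Thus $m'$ spreads $T'$.
\end{proof}

Iterating this step gives our first family of moduli.

\begin{lemma}\label{lm:iterate}
Let $2\le t\le20k$. In time $W^{O(1)}$ one can list a family of $W^{O(1)}$ moduli that is $(t,1/60)$-isolating on $\{0,\ldots,N-1\}$. Every member $P$ has $\poly(\log N)$ bits and satisfies $300\le P\le2^{2^\lambda}$, where $\lambda$ is a positive integer with $\lambda^{16}=O(\log W)$.
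\end{lemma}
\begin{proof}
Let $\ell_0=\lceil\log2n\rceil$. The list of the first $2^{\ell_0}$ primes spreads $\{0,\ldots,N-1\}$. Let $L=\lceil\log\ell_0\rceil$, and let $d$ be the least power of two with $d\ge960L\log t$. Apply Lemma~\ref{lm:step} $L$ times with independent seeds. Let $P$ be $300$ times the least common multiple of the final list.

Fix a nonempty $T$ with $|T|\le t$. By induction, the final list spreads a subset $T_L$ with $\E|T\setminus T_L|\le(8L\log t/d)|T|\le|T|/120$. The elements of $T_L$ are distinct modulo $P$. So each element of $T\setminus T_L$ is congruent to at most one of them, and at most $2|T\setminus T_L|$ elements of $T$ are not isolated. This proves the isolation property.

The successive orders satisfy $\ell_{i+1}\le\ell_i/2+5\log d$, and therefore $\ell_i\le2^{-i}\ell_0+10\log d$. The number of seeds is
\[ \prod_{i<L}d\,2^{6\ell_i}\le2^{12\ell_0}d^{61L}. \]
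The number $P/300$ is a product of distinct primes from the initial list, so it has $\poly(\log N)$ bits. It has at most $2^{\ell_L}(4d)^L=d^{O(L)}$ prime factors, each with $O(\ell_0)=O(2^L)$ bits. So we may take $\lambda=O(L\log d)$.

Finally, $L=O(\log\ell_0)$, $\ell_0=O(\log\log N)$ and $\log d=O(L+\log\log(20k))$. Hence
\[ (L\log d)^{16}\le L^{32}+(\log d)^{32}=O(\log\log N+\log^{4/5}k)=O(\log W). \]
This bounds $\lambda$. It also shows that the number of seeds, the lengths of all lists, and the construction time are $W^{O(1)}$.
\end{proof}

The next lemma reduces the modulus to almost $t$. Its seed is too long for the original domain, but it is short enough once we have reduced modulo $P$.

\begin{lemma}\label{lm:final}
Let $t\ge2$ and $\lambda\ge1$ be integers, and put $W'=2^{\log^{4/5}t+\lambda^{16}}$. In time $(W')^{O(1)}$ one can list a family of $(W')^{O(1)}$ moduli, each at most $t(W')^{O(1)}$, that is $(t,1/60)$-isolating on the integers in $[0,2^{2^\lambda})$.
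\end{lemma}
\begin{proof}
Set
\[ \ell=\lceil\log^{1/4}t\rceil+\lambda+2,\quad d=\lceil(\log t)/\ell\rceil,\quad b=\ell+\log\ell+1,\quad\rho=1+2/\ell. \]
Let $(p_j)_{j\in\zo^\ell}$ be the first $2^\ell$ primes. Each is at most $2^b$. Take $S_1,\ldots,S_d$ from Lemma~\ref{lm:design} with $w=\ell^2$, noting that $(1+\ell^{-2})^\ell\le\rho$. For $y\in\zo^{\ell^3}$ let $Q_y$ be the least common multiple of the primes $p_{y|_{S_i}}$, $i\in[d]$.

Fix a nonempty $T$ with $|T|\le t$. Let $X$ be uniform on $T$, let $y$ be uniform and independent of $X$, and put $Z_i=X\bmod p_{y|_{S_i}}$. We claim that
\begin{equation}\label{eq:gain}
H(Z_i\mid Z_1,\ldots,Z_{i-1},y)\ge\ell-\lambda-1\qquad\text{whenever }\rho b(i-1)\le\log|T|-\ell.
\end{equation}
To see this, fix the bits of $y$ outside $S_i$ and write $j=y|_{S_i}$. As $j$ varies, the variables $Z_1,\ldots,Z_{i-1}$ involve at most $\sum_{i'<i}2^{|S_i\cap S_{i'}|}\le\rho(i-1)$ primes. Let $Y$ record the residues of $X$ modulo all of these primes. Then $(X,Y)$ is independent of $j$, and $(Y,j)$ determines $Z_1,\ldots,Z_{i-1}$. So it suffices to bound $H(Z_i\mid Y,j)$ from below.

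Let $X'$ be an independent copy of $X$ given $Y$. The probability that $X=X'$ is the number of values of $Y$ divided by $|T|$. This is at most $2^{\rho b(i-1)}/|T|\le2^{-\ell}$. If $X\ne X'$, then $p_j$ divides $X-X'$ with probability at most $2^{\lambda-\ell}$. So $X\equiv X'\pmod{p_j}$ with probability at most $2^{\lambda+1-\ell}$, and \eqref{eq:collision} proves \eqref{eq:gain}.

Since $\rho b\ge\ell$, at least $(\log|T|-\ell)/(\rho b)$ indices $i\in[d]$ satisfy the condition in \eqref{eq:gain}. Let $T_{X,y}$ be the set of elements of $T$ congruent to $X$ modulo $Q_y$. By the chain rule,
\[ \E\log|T_{X,y}|=\log|T|-H(Z_1,\ldots,Z_d\mid y)\le\Big(1-\frac{\ell-\lambda-1}{\rho b}\Big)\log t+\ell=:E. \]
By Markov's inequality, $|T_{X,y}|\le2^{120E}$ except with probability $1/120$. Now choose $q$ among the first $\lceil120\cdot2^{120E+\lambda}\rceil$ primes. If $|T_{X,y}|\le2^{120E}$, a union bound shows that $q$ separates $X$ from the rest of $T_{X,y}$ except with probability $1/120$. So the moduli $qQ_y$ form a $(t,1/60)$-isolating family.

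It remains to bound the parameters. We have $\lambda\log^{3/4}t\le\log W'$, as one sees by comparing $\lambda$ with $\log^{1/20}t$. Also $\rho b-(\ell-\lambda-1)=O(\lambda+\log\ell)$. Therefore
\[ E=O\big((\lambda+\log\ell)\log^{3/4}t+\ell\big)=O(\log W'),\qquad\ell^3=O(\log W'), \]
and $\log Q_y\le bd\le\log t+(\log\ell+1)\log^{3/4}t+b=\log t+O(\log W')$.
\end{proof}

We now compose the two families and implement them with samples. Put $\delta=N^{-c-2}\|x\|_1$.

\begin{theorem}\label{th:hash}
Let $2\le t\le20k$. In time $W^{O(1)}$ one can list $W^{O(1)}$ seeds. Each specifies a cyclic shift $a\mapsto\tilde a$ of $\{0,\ldots,N-1\}$, an integer $Q\le tW^{O(1)}$, a hash function $h:\Z_N\to\Z_Q$ and a weight $\psi:\Z_N\to[0,1]$. These can be evaluated in time $\poly(\log N)$, and the following hold.
\begin{enumerate}
\item[(a)] The functions $h$ form a $(t,1/30)$-isolating family.
\item[(b)] For each $a\in\Z_N$, we have $\psi(a)=1$ for all but a $1/30$ fraction of the seeds.
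\item[(c)] For each seed and each positive integer $p\le\poly(N)$, the $Qp$ sums
\[ Y(\beta,\gamma)=\sum_{a:\ h(a)=\beta,\ \tilde a\equiv\gamma\ (\mathrm{mod}\ p)}\psi(a)\,x_a \]
can be computed, each to within $\delta$, in total time $Qp\,\poly(\log N)$. The positions at which $f_x$ is read do not depend on $x$.
\end{enumerate}
\end{theorem}
\begin{proof}
A seed consists of $P$ from Lemma~\ref{lm:iterate}, $Q$ from Lemma~\ref{lm:final} with the same $\lambda$, and $i,i'\in\{0,\ldots,299\}$. Note that $W'=W^{O(1)}$. Put $o=\lfloor i\eta N\rfloor$ and $o'=\lfloor i'\eta P\rfloor$. Take $\varphi$ from Lemma~\ref{lm:window}, with $r$ a sufficiently large multiple of $n$, and define
\[ \tilde a=(a+o)\bmod N,\quad b(a)=(\tilde a+o')\bmod P,\quad h(a)=b(a)\bmod Q,\quad\psi(a)=\varphi\Big(\frac{\tilde a}{N}\Big)\varphi\Big(\frac{b(a)}{P}\Big). \]

For (a), fix $T$ with $|T|\le t$. In expectation, at most $|T|/60$ elements are not isolated by $b$. The remaining elements map injectively into $b(T)$. Given $b$, in expectation at most $|T|/60$ elements of $b(T)$ are not isolated modulo $Q$.

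For (b), $\tilde a/N$ is within $1/N\le\eta$ of $a/N+i\eta$ modulo $1$. So $\varphi(\tilde a/N)\ne1$ forces $a/N+i\eta$ to be within $2\eta$ of an integer. This happens for at most $5$ of the $300$ values of $i$. Since $P\ge300$, the same argument applies to the second factor of $\psi$.

For (c), let $F(\tau)=\sum_a\varphi(\tilde a/N)\,x_a\,e(\tilde a\tau)$. We have $\sum_ax_ae(\tilde aj/N)=e(oj/N)f_x(j)$. So Lemma~\ref{lm:window} with $M=N$ approximates any value of $F$ from $O(r)$ samples. The Fourier transform of $Y$ at $(u,u')\in\Z_Q\times\Z_p$ is
\[ \sum_a\psi(a)\,x_a\,e\Big(\frac{b(a)u}{Q}+\frac{\tilde au'}{p}\Big)=\sum_{b=0}^{P-1}\varphi(b/P)\,y_b\,e(bu/Q), \]
where $y_b=\sum_{a:\,b(a)=b}\varphi(\tilde a/N)\,x_a\,e(\tilde au'/p)$. Here $\|y\|_1\le\|x\|_1$, and for every integer $j$,
\[ \sum_by_b\,e(bj/P)=e(o'j/P)\,F(j/P+u'/p). \]
So Lemma~\ref{lm:window} with $M=P$ approximates each Fourier coefficient of $Y$ from $O(r)$ values of $F$. The vector $y$ is never written down. Each coefficient costs $O(r^2)$ samples and has error $O(r\pi^{-r})\|x\|_1\le\delta$. The inverse transform averages the coefficients with unimodular weights, so it gives every $Y(\beta,\gamma)$ to within $\delta$.
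\end{proof}

We turn to recovery. Call a vector \emph{$(t,A_1,A_2)$-compressible} if setting at most $t$ of its entries to zero leaves a vector with $\ell_1$ norm at most $A_1$ and $\ell_2$ norm at most $A_2$. One round of the decoder halves $t$. It does not need to know $A_1$ or $A_2$.

\begin{lemma}\label{lm:halve}
Let $1\le t\le10k$ be an integer and let $N^{-3}\le\mu\le1$. Given an $O(k)$-sparse $z$, one can compute a $t$-sparse $u$ with the following property. If $x-z$ is $(t,A_1,A_2)$-compressible, then $x-z-u$ is
\[ \big(t/2,\ A_1+32t\Delta,\ A_2+32\sqrt t\,\Delta\big)\text{-compressible},\qquad\text{where }\Delta=\frac{16\mu A_1}{t}+\delta. \]
The computation takes time $(t\mu^{-2}+k\mu^{-1})W^{O(1)}$. It reads $f_x$ at positions that do not depend on $x$ or $z$ and can be listed in time $t\mu^{-2}W^{O(1)}$.
\end{lemma}
\begin{proof}
Write $v=x-z$. A \emph{trial} consists of a seed from Theorem~\ref{th:hash}, applied with $2t$ in place of $t$, and one of the first $R=\lceil n/\mu\rceil$ primes $p$. The \emph{bucket} of $a$ in this trial is $(h(a),\tilde a\bmod p)$. The procedure is as follows.
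\begin{enumerate}
\item In each trial compute the weighted bucket sums of $v$, and of the vectors $(v_ae(2^ia/N))_a$ for $0\le i\le n$, to within $\delta$. To do so, apply Theorem~\ref{th:hash}(c) to $f_x$ and to its shifts $j\mapsto f_x(j+2^i)$, and subtract the contribution of $z$ directly.
\item Run the procedure of Lemma~\ref{lm:locate} on each bucket, obtaining at most one index from it. Call an index a \emph{candidate} if it is obtained in more than half of the trials.
\item For each candidate $a$, let $\bar v_a$ be the median over all trials of the computed sum of $v$ in the bucket of $a$. Take medians of real and imaginary parts separately. Put $\bar v_a=0$ for all other $a$.
\item Let $V$ index $t$ entries of $\bar v$ of largest modulus. Output the restriction $u$ of $\bar v$ to $V$.
\end{enumerate}
There are $\mu^{-1}W^{O(1)}$ trials, each with at most $B=t\mu^{-1}W^{O(1)}$ buckets. There are at most $2B$ candidates. So all the work takes time $t\mu^{-2}W^{O(1)}$, except for subtracting $z$, which takes time $k\mu^{-1}W^{O(1)}$.

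Choose a set $\Gamma$ of exactly $t$ indices such that zeroing $v$ on $\Gamma$ leaves a vector $\nu$ with $\|\nu\|_1\le A_1$ and $\|\nu\|_2\le A_2$. Say that $a$ is \emph{clean} in a trial if $\psi(a)=1$ and the other entries of $v$ in its bucket have $\ell_1$ norm at most $16\mu A_1/t$. Let $U$ be the set of indices that are clean in at most half of the trials.

We first show that $|U|<t/4$. Otherwise choose $U'\subseteq U$ of size $\lceil t/4\rceil$, and let $T=U'\cup\Gamma$. Then $|T|\le2t$ and $|T|\le5|U'|$. Choose $a\in U'$ and a trial at random. The probability that $h$ does not isolate $a$ in $T$ is at most $5/30$. The probability that $\psi(a)\ne1$ is at most $1/30$.

For a fixed seed, the isolated elements of $U'$ lie in distinct fibers of $h$. All other indices in these fibers lie outside $\Gamma$, so their entries have total $\ell_1$ norm at most $A_1$. Each such index shares a bucket with the isolated element of its fiber for at most $n\le\mu R$ of the primes. Hence the $\ell_1$ norm of the other entries in the bucket of $a$, counted as zero when $a$ is not isolated, has expectation at most $\mu A_1/|U'|\le4\mu A_1/t$. It exceeds $16\mu A_1/t$ with probability at most $1/4$. So $a$ fails to be clean with probability at most $6/30+1/4<1/2$. This contradicts $U'\subseteq U$.

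Next we show that
\begin{equation}\label{eq:estimate}
|\bar v_a-v_a|\le8\Delta\qquad\text{for all }a\notin U.
\end{equation}
Whenever $a$ is clean, the sums computed for its bucket are within $\Delta$ of $v_a$ and of $v_ae(2^ia/N)$, respectively. So if $a\notin U$ is a candidate, its median is within $\sqrt2\Delta$ of $v_a$. If $a\notin U$ is not a candidate, Lemma~\ref{lm:locate} implies $|v_a|\le8\Delta$. This proves \eqref{eq:estimate}.

Finally, since $|\Gamma|=|V|$, we can pair each $a\in\Gamma\setminus V$ with its own partner $a'\in V\setminus\Gamma$. If neither lies in $U$, then by \eqref{eq:estimate},
\[ |v_a|\le|\bar v_a|+8\Delta\le|\bar v_{a'}|+8\Delta\le|\nu_{a'}|+16\Delta. \]
In $v-u$, zero out the entries in $U\cap V$, and the entries $a\in\Gamma\setminus V$ such that $a$ or its partner lies in $U$. This affects at most $2|U|<t/2$ entries. The resulting vector equals $\nu$ outside $\Gamma\cup V$, and its entries on $V$ have modulus at most $8\Delta$. Now swap the two entries of each pair, which changes no norm. Every entry $a\in\Gamma\cup V$ then has modulus at most $|\nu_a|+16\Delta$. Since $|\Gamma\cup V|\le2t$, the triangle inequality gives both norm bounds.
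\end{proof}

The main theorem follows by running these rounds until no large entries remain.

\begin{proof}[Proof of Theorem~\ref{th:main}]
Let $K$ be the least power of two with $K\ge5k$, so that $K<10k\le N$. Put $L=1+\log K$ and $\sigma=\sigma_k(x)$. After the $K$ largest entries of $x$ are removed, the rest have $\ell_1$ norm at most $\sigma$ and modulus at most $\sigma/(K-k)\le\sigma/(4k)$. So $x$ is $(K,\sigma,\sigma/(2\sqrt k))$-compressible.

Start with $z=0$. For $t=K,K/2,\ldots,1$, apply Lemma~\ref{lm:halve} with $\mu=\mu_t$ and add its output to $z$. We take
\[ \mu_t=\frac1{2048L}\quad\text{for (i)},\qquad\qquad\mu_t=\frac{\sqrt{t/K}}{2048L}\quad\text{for (ii)}. \]
The vector $z$ is always $2K$-sparse. At the end, $x-z$ is $(1/2,A_1,A_2)$-compressible, which means that $\|x-z\|_1\le A_1$ and $\|x-z\|_2\le A_2$.

Each round replaces $A_1$ by $(1+512\mu_t)A_1+32t\delta$. In both cases $\prod_t(1+512\mu_t)\le\exp(1/4)<2$. So throughout,
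\[ A_1\le2\sigma+128K\delta\le2\sigma+N^{-c}\|x\|_1. \]
This is the error bound in (i). In case (ii), each round increases $A_2$ by
\[ \frac{512\mu_tA_1}{\sqrt t}+32\sqrt t\,\delta=\frac{A_1}{4L\sqrt K}+32\sqrt t\,\delta. \]
Summing over the $L$ rounds gives
\[ A_2\le\frac{\sigma}{2\sqrt k}+\frac{\sigma}{2\sqrt K}+142\sqrt K\,\delta\le\frac{\sigma}{\sqrt k}+N^{-c}\|x\|_1. \]

In both cases $t\mu_t^{-2}=O(KL^2)$ in every round. So the set $\Omega$ of all positions read by the two algorithms has size $kW^{O(1)}$ and can be listed in that time. The remaining term $k\mu_t^{-1}$ in the running time is $O(kL)$ in case (i) and $O(k^{3/2}L)$ in case (ii).
\end{proof}

The corollary follows by the standard null space argument (see \cite{KT}).

\begin{proof}[Proof of Corollary~\ref{cor:bp}]
If $64k>N$, take $\Omega=\Z_N$. Otherwise take $\Omega$ from Theorem~\ref{th:main} with sparsity $64k$ and $c=1$. On the zero signal, algorithm (ii) must output zero. It therefore outputs zero for every $v$ such that $f_v$ vanishes on $\Omega$. Every such $v$ thus satisfies
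\[ \|v\|_2\le\frac{\|v\|_1}{8\sqrt k}+\frac{\|v\|_1}{N}\le\frac{\|v\|_1}{4\sqrt k}. \]
Apply this to $v=z-x$, and let $S$ index the $k$ largest entries of $x$. Then $\|v_S\|_1\le\sqrt k\|v\|_2\le\|v\|_1/4$. From $\|z\|_1\le\|x\|_1$ we get $\|v_{S^c}\|_1\le\|v_S\|_1+2\sigma_k(x)$. Hence $\|v\|_1\le\|v\|_1/2+2\sigma_k(x)$. So $\|v\|_1\le4\sigma_k(x)$ and $\|v\|_2\le\sigma_k(x)/\sqrt k$.
\end{proof}

\end{document}
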